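\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\h{{\widehat h}}
\def\K{{\overline K}}
\def\ord{{\rm ord}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{On eventually stable families of rational functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We settle the eventual stability conjecture of Jones and Levy over function fields of characteristic zero. If a rational function $A$ is neither isotrivial nor a Latt\`es map, and $c$ is not periodic, then the number of irreducible factors of $A^{\circ n}(z)-c$ is bounded. Latt\`es maps are true exceptions.
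\end{abstract}

\section{Introduction}

Let $K$ be a field, $A\in K(z)$ a rational function of degree $d\geq 2$, and $c\in\P^1(K)$. The equation $A^{\circ n}(z)=c$ is given by a binary form of degree $d^n$. The pair $(A,c)$ is called {\it eventually stable} if the number of irreducible factors of this form over $K$, counted with multiplicities, is bounded as $n\to\infty$. In this paper $K=\C(R)$ is the field of meromorphic functions on a compact Riemann surface $R$. Thus $A$ is a family of rational functions $A_t$, $t\in R$, and the factors correspond to the components, dominating $R$, of the curve
\begin{equation}\label{curve}
A_t^{\circ n}(z)=c(t).
\end{equation}
The function $A$ is called {\it isotrivial} if it is conjugate over $\K$ to a function with constant coefficients. It is a {\it Latt\`es map} if $A\circ\pi=\pi\circ B$ for a curve $E$ of genus one over $\K$ and non-constant morphisms $B:E\to E$ and $\pi:E\to\P^1$.

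If $A$ does not depend on $t$ and $c$ is not constant, then \eqref{curve} is the fiber product of $A^{\circ n}$ and $c$, so it has at most $\deg c$ components. Such fiber products underlie the theory of generalized Latt\`es maps of Pakovich \cite{p1}. For these maps one can choose $c$ of degree at least two so that all the curves \eqref{curve} are irreducible and of genus zero or one. The pairs for which every curve \eqref{curve} has a component of genus zero or one are described in \cite{p2}.

Once $A$ depends on $t$, the degrees of \eqref{curve} in both variables grow exponentially, and there is no evident bound for the number of components. Jones and Levy \cite{jl} conjectured that $(A,c)$ is eventually stable whenever $c$ is not periodic, provided that $K$ is a number field, or $K$ is a function field and $A$ is not isotrivial. The known results concern functions of a special form, or with a special reduction at some place (see \cite{hjm}, \cite{jl}). In particular, the polynomials $z^q+u$ over function fields, where $q$ is a prime power, are treated in \cite{bd}. Eventual stability is necessary for any analogue of the Serre open image theorem for the Galois action on the iterated preimages of $c$. It remains one of the conditions even in the criterion of Bridy and Tucker \cite{bt} for cubic polynomials over function fields.

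Our main result is the following statement.

\begin{theorem}\label{main}
Let $A\in K(z)$ be a rational function of degree $d\geq 2$ which is neither isotrivial nor a Latt\`es map, and $c\in\P^1(K)$. Then the following conditions are equivalent.
\begin{enumerate}
\item The point $c$ is not periodic.
\item The pair $(A,c)$ is eventually stable.
\item There exists $n_0$ such that $[K(x):K(A(x))]=d$ for every solution $x$ of $A^{\circ n}(x)=c$ with $n\geq n_0$.
\end{enumerate}
\end{theorem}

Neither assumption on $A$ can be omitted. If $A$ and $c$ are both constant in $t$, then all the factors are linear. If $A$ is the Latt\`es map induced by the multiplication by $6$ on the curve $y^2=x(x-1)(x-t)$, then $c=0$ is not periodic. However, among the solutions of $A^{\circ n}(x)=0$ there are abscissas of points of each of the orders $2^{n+1}3^k$, $0\leq k\leq n$, so there are at least $n+1$ factors. The theorem shows that families of generalized Latt\`es maps give no exceptions beyond the isotrivial ones and the ordinary Latt\`es maps. It extends to function fields of any transcendence degree over any field of characteristic zero (Corollary \ref{fg}).

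Our second result concerns arbitrary points of small canonical height $\h$.

\begin{theorem}\label{leh}
Let $A$ be as in Theorem \ref{main}. Then there exists $C>0$ such that for every $x\in\P^1(\K)$ of degree $a=[K(x):K]$ the following holds. If $x$ is preperiodic, then its orbit contains at most $C\log 2a$ points. Otherwise,
$$\h(x)\geq (2a)^{-C}.$$
\end{theorem}

Thus, in any such family, the degree of every irreducible curve of periodic points is exponential in the period. Baker \cite{b2} proved that $\h$ has a positive lower bound on the non-preperiodic points defined over a fixed field, and the genus and gonality of curves of small height are studied by Ji and Xie in \cite{jx}. The analogue of the dynamical Lehmer conjecture (see \cite{sil}) predicts a lower bound of the order $1/a$. As Sookdeo \cite{so} observed, such a bound would imply eventual stability for non-preperiodic $c$. We do not obtain the exponent one, and Theorem \ref{leh} is only the first half of the proof of Theorem \ref{main}.

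Both halves rest on an inequality for the number of tangencies between a meromorphic function and a finite set $S$ of algebraic functions (Theorem \ref{abc}). It has the shape of Yamanoi's second main theorem for moving targets \cite{ya}, but its constants do not depend on the cardinality of $S$. This allows us to take for $S$ first a long piece of an orbit, and then a whole component of \eqref{curve}. The first choice shows that degrees grow exponentially along every backward orbit of $c$. The second shows that a component can split at the step $n$ only if its degree has hardly grown during a fixed proportion of the preceding steps. The proof of the inequality is topological, and the conjecture of Jones and Levy remains open over number fields and in positive characteristic.

The plan of the paper is the following. In the second section we collect the necessary facts about heights and intersection numbers. In the third section we prove the inequality for tangencies. In the fourth section we estimate intersections of points of small height with each other and with a fixed point. In the fifth section we prove Theorem \ref{leh}, and in the sixth section we prove Theorem \ref{main} and its corollaries.

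\section{Heights and intersection numbers}

In this section we fix the notation and recall some known results. We write $u^+=\max\{u,0\}$. The letter $C$ denotes positive constants, which may change from line to line.

Let $X$ be a compact Riemann surface and $p\in X$. Any $x\in\P^1(\C(X))$ is represented near $p$ by a {\it primitive vector}, that is, by a pair of holomorphic germs which do not both vanish at $p$. For $x\neq y$ we denote by $(x,y)_p$ the order at $p$ of the determinant of the corresponding vectors, and we set $(x,x)_p=\infty$. This is the local intersection number of the graphs of $x$ and $y$. We say that $x$ and $y$ {\it meet} at $p$ if $(x,y)_p>0$. For $x\neq y$ we have
\begin{equation}\label{ultra}
(x,y)_p\geq\min\{(x,z)_p,(y,z)_p\},\qquad \sum_{p\in X}(x,y)_p=\deg x+\deg y.
\end{equation}

For every $p$ we fix an embedding of $\overline{\C(X)}$ into the field of Puiseux series at $p$. Then the same definition gives a rational number $(x,y)_p$ for algebraic functions $x,y$ on $X$. If they become single-valued on a Galois covering $X'\to X$ of degree $D$, and $p'\in X'$ corresponds to the chosen embedding, then $(x,y)_{p'}$ equals $(x,y)_p$ times the ramification index. Thus, for a maximum or a sum of such numbers over a Galois-invariant set of pairs, the total over $X'$ is $D$ times the total over $X$. Accordingly, we define $\deg x$ relative to $X$ as the degree of $x$ on $X'$ divided by $D$.

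The {\it height} $h(x)$ of $x\in\P^1(\K)$ is its degree relative to $R$. The {\it canonical height} $\h(x)=\lim d^{-n}h(A^{\circ n}(x))$ is non-negative and Galois-invariant, vanishes at preperiodic points, and satisfies
$$\h(A(x))=d\,\h(x),\qquad |\h(x)-h(x)|\leq C$$
(see \cite{cs}). If $A$ is not isotrivial, then $\h$ vanishes only at preperiodic points, by a theorem of Baker \cite{b2}. Further, an algebraic family all of whose critical points are preperiodic is isotrivial or consists of Latt\`es maps, by a theorem of McMullen \cite{mc} based on the Thurston rigidity. Together these results give the following statement, which is the only way in which our assumptions on $A$ are used.

\begin{theorem}\label{crit}
If $A$ is neither isotrivial nor a Latt\`es map, then $A$ has a critical point $z_0\in\P^1(\K)$ with $\h(z_0)>0$. \qed
\end{theorem}

Let $X\to R$ be a branched covering of degree $D$. For $p\in X$, represent $A$ by a pair $F$ of binary forms whose coefficients are holomorphic at $p$ and do not all vanish there. Denote by $\rho_p$ the order at $p$ of the resultant of $F$. We call $p$ {\it good} if $\rho_p=0$, and {\it bad} otherwise. The sum of all $\rho_p$ is $D$ times a constant depending only on $A$. In particular, there are at most $CD$ bad points. Near the fiber over a good point, $A_t(z)$ is a holomorphic map of both variables.

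\begin{lemma}\label{lip}
For any $x,y\in\P^1(\C(X))$ we have
\begin{equation}\label{lipeq}
(A(x),A(y))_p\geq (x,y)_p-\rho_p.
\end{equation}
Furthermore, let $t$ be a local parameter at $p$, and $\Phi(t,\zeta)$ a pair of holomorphic germs congruent modulo $t^j$ to a primitive vector $\xi(t)$. If $j>k\rho_p$, then $A_t^{\circ k}(\Phi(t,\zeta))$ is a germ of a holomorphic map to $\C\P^1$.
\end{lemma}

\begin{proof}
We have $F(\xi)=t^e\xi_1$, where $\xi_1$ is primitive and $0\leq e\leq\rho_p$. Since $F(\Phi)\equiv F(\xi)$ modulo $t^j$, for $j>\rho_p$ the vector $t^{-e}F(\Phi)$ is holomorphic and congruent to $\xi_1$ modulo $t^{j-\rho_p}$. Repeating this $k$ times, we obtain the second statement. The first one follows as well, since for $j=(x,y)_p>0$ the points $x$ and $y$ are represented by primitive vectors congruent modulo $t^j$.
\end{proof}

We also need intersection numbers on other curves. Let $Y$ be a smooth projective geometrically irreducible curve over $K$, and $\pi:Y\to\P^1$ a non-constant morphism. By a {\it model} of $(Y,\pi)$ we mean a smooth projective surface $\mathcal Y\to R$ with the generic fiber $Y$, such that all its fibers are reduced nodal curves and $\pi$ extends to a morphism $\mathcal Y\to\C\P^1$. By the semistable reduction theorem \cite{kk}, a model exists after a finite extension of $K$, and it can be chosen to serve for finitely many morphisms $\pi$ at once. For $Y=\P^1$ and $\pi=z$ we take $\mathcal Y=R\times\C\P^1$.

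For $X\to R$ of degree $D$, let $\mathcal Y_X$ be the minimal resolution of $\mathcal Y\times_RX$. We identify points of $Y(\C(X))$ with sections of $\mathcal Y_X\to X$, and denote by $(y,y')_p$ their intersection number over $p$. These numbers satisfy the inequality in \eqref{ultra}, and
\begin{equation}\label{push}
(\pi(y),\pi(y'))_p\geq (y,y')_p.
\end{equation}
The singularities of $\mathcal Y\times_RX$ are rational double points. Hence the relative canonical class $\omega$ of $\mathcal Y_X$ is the pullback of that of $\mathcal Y$, and $\omega\cdot y/D$ is a Weil height on $Y(\K)$. Since $h\circ\pi$ is a height associated with an ample divisor, the adjunction formula gives
\begin{equation}\label{self}
-y^2=\omega\cdot y\leq CD\big(1+h(\pi(y))\big),
\end{equation}
where $C$ does not depend on $X$ and $y$.

\section{Braids and tangencies}

In this section we prove the inequality for tangencies. The proof follows the classical proof of the Milnor--Wood inequality \cite{wo}. Related arguments are used to bound self-intersections of sections of surface bundles and Lefschetz fibrations (see \cite{sm}, \cite{bkm}).

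Let $B_N$, $N\geq 2$, be the braid group, and $\Delta^2$ the full twist, which is central in $B_N$. Say that a braid is {\it split} if it is conjugate to a word in the standard generators in which one of the generators does not occur. The {\it twist number} of Malyutin \cite{ma}, also known as the fractional Dehn twist coefficient, is a conjugation-invariant function $\tau:B_N\to\R$ which vanishes on split braids and satisfies
\begin{equation}\label{tw}
\tau(\Delta^2)=1,\qquad \tau(\beta^k)=k\tau(\beta),\qquad |\tau(\alpha\beta)-\tau(\alpha)-\tau(\beta)|\leq 1
\end{equation}
for all braids $\alpha,\beta$ and integers $k$. It is the translation number for the Nielsen--Thurston action of $B_N$ on the real line, in which $\Delta^2$ acts as the unit translation. A split braid preserves an essential arc with endpoints on the boundary of the punctured disc, and therefore has a fixed point.

\begin{theorem}\label{abc}
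Let $X$ be a compact Riemann surface of genus $g$, and $S$ a finite Galois-invariant subset of $\P^1(\overline{\C(X)})$ with at least two elements. Let $\Sigma\subset X$ be a finite set containing all points at which two elements of $S$ meet. For $w\in\P^1(\C(X))\setminus S$ set $\ell_p=\max_{s\in S}(w,s)_p$. Then
\begin{equation}\label{abceq}
\sum_{p\in\Sigma}\ell_p+\sum_{p\notin\Sigma}(\ell_p-1)^+\leq 2g+|\Sigma|+2\deg w+2\max_{s\in S}\deg s.
\end{equation}
\end{theorem}

\begin{proof}
The Galois covering of $X$ defined by $S$ is unramified outside $\Sigma$. When we pass to this covering and to the preimage of $\Sigma$, the left side of \eqref{abceq}, the degrees, and the number $2g-2+|\Sigma|$ are multiplied by the degree of the covering. Hence we may assume that the elements $s_1,\dots,s_N$ of $S$ are single-valued. Applying a constant M\"obius transformation, we may also assume that they and $w$ are distinct from the constant $\infty$. Let $\Sigma'$ be the union of $\Sigma$ and the set where $\ell_p>0$. It is enough to show that
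\begin{equation}\label{goal}
\sum_{p\in X}\ell_p\leq 2g+|\Sigma'|+2\deg w+\deg s_1+\deg s_2.
\end{equation}

Set $z_i=1/(s_i-w)$. Since $\ord_p(x-y)=(x,y)_p-(x,\infty)_p-(y,\infty)_p$, we have
\begin{equation}\label{ord}
\ord_p(z_i-z_j)=(s_i,s_j)_p-(w,s_i)_p-(w,s_j)_p+2(w,\infty)_p.
\end{equation}
Let $\nu_p$ be the minimum of these numbers over $i\neq j$. For $p\notin\Sigma'$ all of them are equal to $\nu_p$. For an arbitrary $p$, choose $i$ with $(w,s_i)_p=\ell_p$. By \eqref{ultra}, there exists $j\in\{1,2\}$, $j\neq i$, such that $(s_i,s_j)_p\leq(s_1,s_2)_p$. Thus \eqref{ord} gives
$$\ell_p\leq-\nu_p+(s_1,s_2)_p+2(w,\infty)_p.$$
Summing over $p$, we see that \eqref{goal} follows from the inequality
\begin{equation}\label{mw}
\Big|\sum_{p\in X}\nu_p\Big|\leq 2g+|\Sigma'|.
\end{equation}

Remove from $X$ the set $\Sigma'$ and the points where $\nu_p\neq0$. On the remaining surface the functions $z_i-z_1$, $1\leq i\leq N$, take finite and pairwise distinct values, so they define a homomorphism from its fundamental group to $B_N$. Let $p$ be a removed point and $t$ a local parameter at $p$. The functions
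$$\zeta_i=t^{-\nu_p}(z_i-z_1),\qquad 1\leq i\leq N,$$
are holomorphic at $p$, and their values at $p$ are not all equal. A small loop around $p$ is mapped to $\Delta^{2\nu_p}\gamma_p$, where $\gamma_p$ is conjugate to the braid traced by $\zeta_1,\dots,\zeta_N$. Along this loop each $\zeta_i$ stays in a small disc around $\zeta_i(p)$. There are at least two such discs, and they are disjoint. Therefore, $\gamma_p$ is split. If $p\notin\Sigma'$, then all the values $\zeta_i(p)$ are distinct, and $\gamma_p=1$.

Since $\Delta^2$ is central, the standard relation in the fundamental group takes the form
$$\prod_{k=1}^g[\alpha_k,\beta_k]\prod_{p\in\Sigma'}\gamma_p=\Delta^{-2\sum\nu_p}.$$
We have $\tau(\gamma_p)=0$. Furthermore, $|\tau([\alpha,\beta])|\leq1$ by \eqref{tw}, since $\tau(\alpha\beta\alpha^{-1})+\tau(\beta^{-1})=0$. As the product contains $g+|\Sigma'|$ factors, \eqref{tw} now implies \eqref{mw}.
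\end{proof}

\section{Points of small height and the Hodge index theorem}

In this section we show that points of small height meet each other rarely, while they meet any fixed point of positive height often. The estimates are a geometric form of Baker's inequality for dynamical Green functions \cite{b1} and of the quantitative equidistribution theorem of Favre and Rivera-Letelier \cite{fr}. We give a proof, since we need them on curves of arbitrary genus.

Fix a pair $(Y,\pi)$ with a model, a point $y_0\in Y(K)$, and a number $C_0>0$. The constants in this section depend only on these data and on $A$.

\begin{proposition}\label{hodge}
Let $X\to R$ be a covering of degree $D$, and $y_1,\dots,y_N$ distinct points of $Y(\C(X))$ with $\h(\pi(y_i))\leq C_0/N$. Then for any integer $M\geq\log_dN+1$ we have
\begin{equation}\label{ha}
\sum_{p\in X}\ \sum_{1\leq i\neq j\leq N}\big((y_i,y_j)_p-M\rho_p\big)^+\leq CDNM.
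\end{equation}
Furthermore, if $y_0$ is not one of these points, then
\begin{equation}\label{hb}
\bigg|\sum_{p\in X}\sum_{i=1}^N\big((y_i,y_0)_p-M\rho_p\big)^+-DN\,\frac{\h(\pi(y_0))}{\deg\pi}\bigg|\leq CDM\sqrt N.
\end{equation}
\end{proposition}

\begin{proof}
For each bad $p$, blow up the points of the fiber of $\mathcal Y_X$ over $p$ which lie on the sections $y_0,y_1,\dots,y_N$. Repeat this with the strict transforms of the sections, $M\rho_p$ times in all. We keep the notation $y_i$ for the strict transforms. For distinct sections we now have
$$y_i\cdot y_j=\sum_{p\in X}\big((y_i,y_j)_p-M\rho_p\big)^+.$$
Each self-intersection drops by $M\sum\rho_p$, so that $y_i^2\geq-CDM$ by \eqref{self}.

Set $k=M-1$ and $\varphi=A^{\circ k}\circ\pi$. The map $\varphi$ is holomorphic over good points. Over a bad point $p$, choose coordinates $(t,\zeta)$ on $\mathcal Y_X$ in which $y_i$ is given by $\zeta=0$. Near the strict transform we have the coordinates $(t,\zeta')$, where $\zeta=t^{M\rho_p}\zeta'$. By Lemma \ref{lip}, $\varphi$ is holomorphic there too. Thus, after further blow-ups away from the sections, $\varphi$ becomes a morphism to $\C\P^1$.

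Let $T$ be the class of a fiber of $\varphi$ divided by $d^k\deg\pi$, and $E$ the class of a fiber of the projection to $X$. Then $T^2=0$ and $T\cdot E=1$. Since $d^k\geq N$, we also have
$$T\cdot y_i=\frac{D\,h(A^{\circ k}(\pi(y_i)))}{d^k\deg\pi}=D\,\frac{\h(\pi(y_i))}{\deg\pi}+O\Big(\frac DN\Big),\qquad 0\leq i\leq N.$$
In particular, $0\leq T\cdot Z\leq CD$ for $Z=y_1+\dots+y_N$.

The classes $\alpha=Z-NT$ and $\beta=y_0-T$ are orthogonal to $E$. By the Hodge index theorem, the intersection form is negative semi-definite on the orthogonal complement of $E$. Therefore,
$$0\geq\alpha^2=\sum_{1\leq i\neq j\leq N}y_i\cdot y_j+\sum_{i=1}^Ny_i^2-2N\,T\cdot Z\geq\sum_{1\leq i\neq j\leq N}y_i\cdot y_j-CDNM.$$
This proves \eqref{ha}, and shows that $|\alpha^2|\leq CDNM$. Similarly,
$$|\beta^2|=-y_0^2+2\,T\cdot y_0\leq CDM.$$
By the Cauchy--Schwarz inequality, $|\alpha\cdot\beta|\leq CDM\sqrt N$. Since
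$$\alpha\cdot\beta=Z\cdot y_0-N\,T\cdot y_0-T\cdot Z,$$
we obtain \eqref{hb}.
\end{proof}

For $x\in\P^1(\K)$ we denote by $g(x)$ the genus of the field $K(x)$. We denote by $\Sigma(x)$ the subset of $R$ consisting of the bad points and the points at which two distinct conjugates of $x$ meet.

\begin{corollary}\label{disc}
Let $x\in\P^1(\K)$ be a point of degree $a$ with $\h(x)\leq C_0/a$. Then
$$|\Sigma(x)|\leq Ca\log2a,\qquad g(x)\leq Ca\log 2a.$$
\end{corollary}

\begin{proof}
Let $x_1,\dots,x_a$ be the conjugates of $x$, and $\delta_t=\sum_{i\neq j}(x_i,x_j)_t$ for $t\in R$. Applying \eqref{ha} to $Y=\P^1$ and the Galois closure of $K(x)$, we see that the sum of $\delta_t$ over good $t$ is at most $Ca\log2a$. The number $\delta_t$ is an integer, being the order of the discriminant of the minimal binary form of $x$, normalized at $t$. This gives the first inequality. A place of $K(x)$ over $t$ with the ramification index $e$ corresponds to $e$ conjugates with pairwise intersection numbers at least $1/e$, so it contributes at least $e-1$ to $\delta_t$. The total ramification over each bad point is less than $a$. Thus, the second inequality follows from the Riemann--Hurwitz formula.
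\end{proof}

\section{Degrees of points of small height}

In this section we prove Theorem \ref{leh}. From now on, $A$ is neither isotrivial nor a Latt\`es map. We start by showing that a long piece of an orbit of small height can be defined only over a field of large genus.

\begin{theorem}\label{genus}
There exists $C>0$ with the following property. If $x\in\P^1(\K)$ and the points $x_i=A^{\circ i}(x)$, $0\leq i<2N$, are distinct and satisfy $\h(x_i)\leq1/N$, then
\begin{equation}\label{geneq}
N\leq C\Big(1+\frac{g(x)}{[K(x):K]}\Big).
\end{equation}
\end{theorem}

\begin{proof}
By the Riemann--Hurwitz formula, a fixed finite extension of $K$ increases the right side of \eqref{geneq} by at most a bounded factor. So we may assume that the critical point $z_0$ from Theorem \ref{crit} is defined over $K$. We may also assume that $N$ is large. In particular, $z_0$ and $w=A(z_0)$ are distinct from all $x_i$. Let $X$ be the Riemann surface of the field $K(x)$, and $D=[K(x):K]$. For $p\in X$ set
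$$m_p=\max_{0\leq i<N}(x_i,z_0)_p.$$

Let us show first that
\begin{equation}\label{max}
\sum_{p\in X}(m_p-\rho_p)^+\geq\frac12\,\h(z_0)DN.
\end{equation}
Set $M_0=\lceil\log_d2N\rceil+1$, $L=\lfloor N^{1/4}\rfloor$, and $M=M_0+L$. By \eqref{hb},
\begin{equation}\label{all}
\sum_{p\in X}\sum_{i<N}\big((x_i,z_0)_p-M\rho_p\big)^+\geq\h(z_0)DN-CDN^{3/4}.
\end{equation}
For each $p$ choose $j=j(p)<N$ with $(x_j,z_0)_p=m_p$. If $i<N$, $i\neq j$, and $0\leq l<L$, then \eqref{ultra} and \eqref{lipeq} give
$$(x_{i+l},x_{j+l})_p-M_0\rho_p\geq(x_i,z_0)_p-M\rho_p.$$
For a fixed $p$, distinct pairs $(i,l)$ give distinct pairs $(i+l,j+l)$. Hence, by \eqref{ha} applied to $x_0,\dots,x_{2N-1}$ and $M_0$, the terms of \eqref{all} with $i\neq j(p)$ contribute at most $CDNM_0/L$. Since $M_0/L\to0$ as $N\to\infty$, this proves \eqref{max}.

Now set $S=\{x_1,\dots,x_N\}$, and let $\Sigma$ consist of the bad points of $X$ and the points at which two elements of $S$ meet. If $x_i,x_j\in S$ meet at a good point $p$, then so do $x_{i+l}$ and $x_{j+l}$ for $0\leq l<N$. Thus $p$ contributes at least $N$ to the left side of \eqref{ha} written for $x_0,\dots,x_{2N-1}$ and $M_0$. It follows that
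$$|\Sigma|\leq CD\log N.$$

Apply Theorem \ref{abc} to $S$, $\Sigma$, and $w$. By \eqref{lipeq}, we have $\ell_p\geq(m_p-\rho_p)^+$ for every $p$. If $p$ is good, then in local coordinates $A_t(z)-w(t)$ is divisible by $(z-z_0(t))^2$, since $z_0$ is critical. Hence $\ell_p\geq2m_p$, and therefore $(\ell_p-1)^+\geq m_p$, as $m_p$ is an integer. Finally, the degrees on $X$ of $w$ and of the elements of $S$ are at most $CD$. Thus, \eqref{abceq} and \eqref{max} yield
$$\frac12\,\h(z_0)DN\leq2g(x)+CD\log N,$$
which implies \eqref{geneq}.
\end{proof}

\noindent{\it Proof of Theorem \ref{leh}.}
We may assume that $\h(x)\leq1/a$. Then, by Corollary \ref{disc}, any $N$ satisfying the assumptions of Theorem \ref{genus} is at most $C\log2a$. If $x$ is preperiodic and its orbit contains $n\geq 2$ points, we can take $N=\lfloor n/2\rfloor$. Otherwise, we can take any $N$ such that $\h(x)\leq d^{-3N}$. Hence $\h(x)>d^{-3(C\log2a+1)}$. \qed

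\section{Fiber products and eventual stability}

In this section we prove Theorem \ref{main}. Call a point $x\in\P^1(\K)$ {\it defective} if
$$[K(x):K(A(x))]<d.$$
Call a component over $\K$ of the curve $A^{\circ m}(x)=A^{\circ m}(y)$ {\it active} if it is distinct from the diagonal and contains a point $(z,z)$ with $\h(z)>0$. The set of active components is finite and Galois-invariant.

\begin{lemma}\label{pair}
There exists $m\geq1$, which does not change under finite extensions of $K$, with the following property. If $x$ is defective and $A^{\circ m}(x)$ is not a critical value of $A^{\circ m}$, then some active component of $A^{\circ m}(x)=A^{\circ m}(y)$ contains a point $(x,\widetilde x)$ such that $\widetilde x$ is not conjugate to $x$ over $K$.
\end{lemma}

\begin{proof}
The field $\K$ is abstractly isomorphic to $\C$, so we may regard $A$ as a single map of the Riemann sphere and use its monodromy. By an {\it active loop} we mean a loop which goes along a path towards a point of positive canonical height, turns once around this point, and returns along the same path. Active loops generate a normal subgroup $H_n$ of the monodromy group of $A^{\circ n}$. Its orbits form a system of blocks, and hence define a decomposition
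$$A^{\circ n}=U_n\circ V_n$$
into rational functions. Here $\deg U_n$ is the number of orbits of $H_n$, and $U_n$ is unramified over the points of positive canonical height. Since
$$|(A^{\circ n})^{-1}\{w\}|\leq|U_n^{-1}\{w\}|\deg V_n,$$
the Riemann--Hurwitz formula gives
$$2-\frac2{\deg U_n}=\sum_{\h(w)=0}\Big(1-\frac{|U_n^{-1}\{w\}|}{\deg U_n}\Big)\leq\sum_{\h(w)=0}\Big(1-\frac{|(A^{\circ n})^{-1}\{w\}|}{d^n}\Big).$$
If extended to all $w$, the last sum is less than two. Among the omitted terms is the one for $w=A(z_0)$, which is at least $1/d$. Therefore, $\deg U_n<2d$.

The map $A$ induces a surjection from the orbits of $H_n$ to the orbits of $H_{n-1}$. Since their number is bounded, this surjection is a bijection for some $n=m$. Then each orbit of $H_m$ is a union of fibers of $A$.

Let now $x$ be as in the lemma, and let $O$ be the set of conjugates of $x$ lying in the fiber of $A^{\circ m}$ through $x$. Since $x$ is defective, $O$ does not contain the whole set $A^{-1}\{A(x)\}$, so $O$ is not $H_m$-invariant. Hence there exist $x'\in O$ and an active loop $\gamma$, around a point $w$ say, such that $\gamma(x')\notin O$. The lifts of the corresponding path which start at $x'$ and at $\gamma(x')$ end at the same point $z$ over $w$. Thus, the component of $A^{\circ m}(x)=A^{\circ m}(y)$ through $(x',\gamma(x'))$ contains $(z,z)$, and is active. It remains to apply an automorphism of $\K$ over $K$ sending $x'$ to $x$.
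\end{proof}

The third condition of Theorem \ref{main} holds over $K$ whenever it holds over a finite extension of $K$. Thus, in proving it we may assume that the following objects are defined over $K$ for every active component: its normalization $Y$, a point $y_0\in Y$ lying over a point $(z,z)$ with $\h(z)>0$, and a model serving for both projections $\pi,\widetilde\pi:Y\to\P^1$.

Let $c\in\P^1(K)$ be a non-periodic point, and let
$$x_0=c,\qquad A(x_n)=x_{n-1},\quad n\geq1,$$
be any of its backward orbits. The points $x_n$ are distinct. Set $a_n=[K(x_n):K]$. Below, all constants, and the meaning of the words ``$n$ is large'', depend on $A$ and $c$ but not on the backward orbit. Clearly,
$$a_{n-1}\leq a_n\leq d^n,\qquad \h(x_n)=\h(c)d^{-n}\leq\h(c)/a_n.$$
Theorem \ref{leh} implies, whether $c$ is preperiodic or not, that there exists $\theta\in(0,1)$ such that for large $n$
\begin{equation}\label{exp}
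a_n\geq d^{\theta n}.
\end{equation}

\begin{proposition}\label{gap}
If $n$ is large and $x_n$ is defective, then
$$a_n\leq Cn\,(d^k+na_{n-k})$$
for every $k$ with $m\leq k\leq n/2$.
\end{proposition}

\begin{proof}
By \eqref{exp}, the point $x_{n-m}$ is not a critical value of $A^{\circ m}$. By Lemma \ref{pair}, one of the curves $Y$ contains a point $y$ such that $\pi(y)=x_n$, and $\widetilde\pi(y)$ is not conjugate to $\pi(y)$. Let $y_1,\dots,y_N$ be the conjugates of $y$. Then $a_n\leq N\leq d^ma_n$ and $\h(\pi(y_i))\leq C/N$. In particular, $y_i\neq y_0$.

Let $X\to R$ be a Galois covering of degree $D$ over which these points are defined, and $M=\lceil\log_dN\rceil+1\leq Cn$. For $p\in X$ and an integer $j\geq1$, denote by $b_{p,j}$ the number of indices $i\geq 1$ with $(y_i,y_0)_p\geq M\rho_p+j$. By \eqref{hb}, and by \eqref{ha} combined with \eqref{ultra}, we have
$$C^{-1}DN\leq\sum_{p,j}b_{p,j}\leq CDN,\qquad\sum_{p,j}b_{p,j}(b_{p,j}-1)\leq CDNM.$$
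By the Cauchy--Schwarz inequality, at least $DN/(CM)$ of the numbers $b_{p,j}$ are non-zero. In other words, the numbers
$$\mu_p=\max_{1\leq i\leq N}\big((y_i,y_0)_p-M\rho_p\big)^+$$
have the sum at least $DN/(CM)$. For $t\in R$, let $\mu_t$ be $\mu_p$ divided by the ramification index, where $p$ is any point over $t$. Then
\begin{equation}\label{mu}
\sum_{t\in R}\mu_t\geq\frac{a_n}{Cn}.
\end{equation}

Apply Theorem \ref{abc} on $R$ to the set $S$ of conjugates of $x_{n-k}$, the set $\Sigma=\Sigma(x_{n-k})$, and $w=A^{\circ k}(z)$, where $z=\pi(y_0)=\widetilde\pi(y_0)$. By \eqref{exp}, we have $|S|\geq2$, and hence also $w\notin S$. Since $A^{\circ k}(\pi(y_i))\in S$, inequalities \eqref{push} and \eqref{lipeq} give
\begin{equation}\label{ell}
\ell_t\geq\mu_t-k\rho_t,\qquad t\in R.
\end{equation}

Let us show that $\ell_{t_0}\geq2$ whenever $t_0\notin\Sigma$ and $\mu_{t_0}>0$. In this case some $y_i$ meets $y_0$ over $t_0$, so the Puiseux series $x=\pi(y_i)$ and $\widetilde x=\widetilde\pi(y_i)$ both take the value $z(t_0)$ at $t_0$. As $k\geq m$, we have
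$$A^{\circ k}(x)=A^{\circ k}(\widetilde x)=s$$
for some $s\in S$. Since $t_0\notin\Sigma$, the series $s$ is a holomorphic germ, and in local coordinates the function
$$\Psi(t,\zeta)=A_t^{\circ k}(\zeta)-s(t)$$
is holomorphic near $(t_0,z(t_0))$. The order of $\Psi(t,z(t))$ at $t_0$ is the positive integer $(w,s)_{t_0}$. Suppose that it equals one. Then the germ of the curve $\Psi=0$ is smooth, and hence irreducible. Both $x$ and $\widetilde x$ are Puiseux expansions of this germ. Therefore, they are conjugate over the field of Laurent series at $t_0$, and so over $K$, contrary to the choice of $y$. Thus, $\ell_{t_0}\geq(w,s)_{t_0}\geq2$.

Together with \eqref{ell}, this shows that $(\ell_t-1)^+\geq\mu_t/2$ for all $t\notin\Sigma$. Hence the left side of \eqref{abceq} is at least $\frac12\sum\mu_t-Ck$. On the other hand, $h(w)\leq Cd^k$, the heights of the elements of $S$ are bounded, and $|\Sigma|\leq Cna_{n-k}$ by Corollary \ref{disc}. Therefore,
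$$\sum_{t\in R}\mu_t\leq C(d^k+na_{n-k}),$$
and the proposition follows from \eqref{mu}.
\end{proof}

\noindent{\it Proof of Theorem \ref{main}.} We prove the implications $1\Rightarrow3\Rightarrow2\Rightarrow1$.

\vskip 0.2cm
\noindent$1\Rightarrow3$. Assume that $n$ is large and $x_n$ is defective, and apply Proposition \ref{gap} with $k=\lfloor\theta n/2\rfloor$. By \eqref{exp}, the term $Cnd^k$ is at most $a_n/2$. Hence
$$a_n\leq n^3a_{n-k}.$$
If none of the points $x_j$ with $n-k<j\leq n-k/2$ were defective, we would have $a_n\geq d^{k/2-1}a_{n-k}$, which is impossible for large $n$. Thus, there exists $n_1$ with the following property: if $n\geq n_1$ and $x_n$ is defective, then some $x_{n'}$ is defective, where
$$n'\leq(1-\theta/5)n,\qquad a_n\leq n^3a_{n'}.$$
Repeating this at most $C\log n$ times, we arrive at an index less than $n_1$. Therefore,
$$a_n\leq n^{C\log n}d^{n_1}$$
whenever $n\geq n_1$ and $x_n$ is defective. By \eqref{exp}, this bounds $n$ by a number which does not depend on the backward orbit.

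\vskip 0.2cm
\noindent$3\Rightarrow2$. Every solution of $A^{\circ n}(x)=c$ has degree at least $d^{n-n_0}$ over $K$. Hence the number of irreducible factors is at most $d^{n_0}$.

\vskip 0.2cm
\noindent$2\Rightarrow1$. If $c$ has period $l$, then for every $j$ the form defining $A^{\circ jl}(z)=c$ is a proper divisor of the form defining $A^{\circ(j+1)l}(z)=c$. Thus, the number of factors is unbounded. \qed

\vskip 0.2cm
For a function $A$ which does not depend on $t$, the genera of the components of \eqref{curve} are $O(d^n)$, and for a generalized Latt\`es map they may even stay bounded. In our situation they always grow faster.

\begin{corollary}
Let $A$ be as in Theorem \ref{main}, and $c\in\P^1(K)$ a non-periodic point. Then for large $n$ the genus of every component of \eqref{curve} dominating $R$ lies between $C^{-1}nd^n$ and $Cnd^n$.
\end{corollary}

\begin{proof}
By Theorem \ref{main}, we have $d^{n-n_0}\leq a_n\leq d^n$. The upper bound follows from Corollary \ref{disc}. The lower bound follows from Theorem \ref{genus} applied to the point $x_n$ and $N=\lfloor n/3\rfloor$.
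\end{proof}

\begin{corollary}
Let $A$ be as in Theorem \ref{main}, and $l\geq1$. Then the number of Galois orbits of points of $\P^1(\K)$ with the preperiod $n$ and the period $l$ is bounded as $n\to\infty$.
\end{corollary}

\begin{proof}
Extend $K$ so that the finitely many points with the preperiod one and the period $l$ become rational, and apply Theorem \ref{main} to each of them.
\end{proof}

In conclusion, we pass to arbitrary function fields of characteristic zero.

\begin{corollary}\label{fg}
Let $k$ be a field of characteristic zero, and $L$ a finitely generated extension of $k$. Let $A\in L(z)$ be a rational function of degree $d\geq 2$ which is not a Latt\`es map and is not conjugate over $\overline L$ to a function defined over $\overline k$. Then $(A,c)$ is eventually stable for every non-periodic $c\in\P^1(L)$.
\end{corollary}

\begin{proof}
Conjugacy classes of rational functions of degree $d$ are the geometric points of an affine variety over $\Q$ (see \cite{sil}). By the assumption, some coordinate $u\in L$ of the class of $A$ is transcendental over $k$. Complete it to a transcendence basis $u,u_1,\dots,u_r$ of $L$, and let $k'$ be the algebraic closure of $k(u_1,\dots,u_r)$. Then $Lk'$ is the function field of a curve over $k'$, and $A$ is not isotrivial over this curve. It is enough to prove eventual stability over $Lk'$. The curve, $A$, and $c$ are defined over a countable algebraically closed subfield of $k'$, which can be embedded into $\C$. Since an extension of an algebraically closed field of constants does not affect irreducibility, the statement follows from Theorem \ref{main}.
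\end{proof}

\end{document}
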